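\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
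\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Unlikely intersections with special cycles]{Unlikely intersections with special cycles on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Zilber--Pink conjecture predicts that a Hodge generic subvariety of dimension $e$ in an orthogonal Shimura variety of dimension $n$ meets the special cycles of codimension $e+1$ in a set that is not Zariski dense. For every $1\leq e\leq n-2$ we show that a positive proportion of the complete intersections of large degree over $\Q$ meet no such cycle at all. Over suitable number fields the proportion is one. We also prove the predicted non-density for every complete subvariety that has no atypical subvarieties of positive dimension and has enough Hecke independent Galois conjugates.
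\end{abstract}

\maketitle

\section{Introduction}

The Shimura variety attached to an even lattice of signature $(n,2)$ contains special cycles of every codimension \cite{Ku}. Their intersections with a subvariety are well understood when the expected dimension is non-negative. Borcherds \cite{Bo} showed that the classes of the special divisors are the coefficients of a modular form, and Bruinier and Zemel \cite{BZ} extended his theorem to toroidal compactifications. As a result, the points at which a curve meets the special divisors are counted, together with boundary terms, by a modular form. This paper is about the opposite case, in which the expected dimension is negative and the cycle classes give no information.

Let $L$ be an even lattice of signature $(n,2)$ with $n\geq3$. Let $M$ be the associated $\operatorname{GSpin}$ Shimura variety of a sufficiently small level, which is a smooth quasi-projective variety of dimension $n$ over $\Q$. A point $P$ of $M$ has a positive definite lattice $L(P)$ of special endomorphisms, and
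\[M^{[k]}=\big\{P\in M(\C)\big|\;\rk L(P)\geq k\big\}\]
is the union of all the special cycles of codimension $k$. If $M$ parametrizes polarized K3 surfaces, then $1+\rk L(P)$ is the Picard number. The conjecture of Zilber and Pink \cite{Pin} contains the following statement.

\begin{conj} \label{ZP}
Let $Y\subseteq M_{\C}$ be an irreducible Hodge generic subvariety of dimension $e$. Then $Y\cap M^{[e+1]}$ is not Zariski dense in $Y$.
\end{conj}

For $e=n-1$ this is a case of the Andr\'e--Oort conjecture. For smaller $e$ the difficulty lies in the subvarieties that are defined over $\Qb$, since transcendental parameters make geometric arguments available; see \cite{Pil}, \cite{BD}, and \cite{Gen}. Over $\Qb$, results of this type for pure Shimura varieties mostly concern curves. Habegger and Pila \cite{HP} treat asymmetric curves in powers of the modular curve, and Daw and Orr \cite{DO} treat curves through the 0-dimensional cusp. More recently all curves in the Siegel threefold \cite{OA} and in $Y(1)^{3}$ \cite{Pa} have been settled. These proofs derive large Galois orbits from height bounds. We know of no earlier case of Conjecture \ref{ZP} over $\Qb$ with $2\leq e\leq n-2$.

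Our first result provides many such cases in every dimension, with a stronger conclusion. Fix a projective embedding over $\Q$ of the Baily--Borel compactification $M^{\mathrm{BB}}$. Take $1\leq e\leq n-2$, and set
\begin{equation} \label{fdef}
c=n-e\qquad\text{and}\qquad f=(e+1)(n+1-e)+1.
\end{equation}
Let $B$ be the affine space of tuples $b=(b_{1},\ldots,b_{c})$ of forms of degrees $d_{1},\ldots,d_{c}$, and let $Y_{b}\subseteq M^{\mathrm{BB}}$ be the common zero locus of $b$. For a number field $K$, densities in $B(\cO_{K})$ are taken with respect to boxes in a $\Z$-basis.

\begin{thm} \label{main}
Assume that $d_{1},\ldots,d_{c}$ are large enough in terms of $n$. For a number field $K$, consider the set of those $b\in B(\cO_{K})$ for which $Y_{b}$ is a smooth complete subvariety of $M$ of pure dimension $e$ satisfying
\[Y_{b}(\C)\cap M^{[e+1]}=\emptyset.\]
\begin{enumerate}[$(i)$]
\item This set has positive lower density for every $K$, and in particular for $K=\Q$.
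\item It has density one if $K$ has infinitely many primes of residue degree at least $f$.
\end{enumerate}
\end{thm}

The condition in part $(ii)$ holds, for instance, when $[K:\Q]\geq f$ and the Galois group of $K$ is cyclic or the full symmetric group. The codimension $e+1$ is optimal, since every subvariety of dimension $e$ meets $M^{[e]}$ (apply \cite{Ogu} repeatedly). The analogous statement for a very general complex $b$ is a dimension count. That argument says nothing over $\Qb$, because there are countably many special cycles to avoid. For $e=0$ the corresponding problem is to find algebraic points at which the Picard number does not jump, for which see Maulik and Poonen \cite{MaP}.

Projecting to the moduli space of K3 surfaces gives the following consequence.

\begin{cor} \label{K3}
Let $d\geq1$ and $1\leq e\leq17$. The coarse moduli space of quasi-polarized K3 surfaces of degree $2d$ contains a complete subvariety of dimension $e$, defined over a number field, all of whose complex points have Picard number at most $e+1$.
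\end{cor}

Our second result applies to individual subvarieties. We say that $Y$ has \emph{no atypical subvarieties of positive dimension} if, for every weakly special subvariety $S$, each component of $Y\cap S$ of positive dimension has dimension at most $\dim Y+\dim S-n$. We call two irreducible subvarieties $Y$ and $Y'$ \emph{Hecke independent} if no irreducible subvariety of $Y\times Y'$ that dominates both factors lies in a proper weakly special subvariety of a component of $M\times M$. For Hodge generic subvarieties of positive dimension, this means that no modular correspondence carries one of them onto the other.

\begin{thm} \label{indiv}
Let $Y\subseteq M_{\Qb}$ be a complete irreducible subvariety of dimension $1\leq e\leq n-2$ with no atypical subvarieties of positive dimension. Assume that for some $\sigma\in\operatorname{Gal}(\Qb/\Q)$ the varieties $Y,\sigma Y,\ldots,\sigma^{f-1}Y$ are pairwise Hecke independent. Then $Y\cap M^{[e+1]}$ is not Zariski dense in $Y$.
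\end{thm}

For a Hodge generic curve the condition on atypical subvarieties is automatic, and $f=2n+1$.

These theorems do not settle Conjecture \ref{ZP} in full. Theorem \ref{indiv} does not apply to a variety that is defined over $\Q$, and neither theorem allows $Y$ to meet the boundary. We also do not treat the special subvarieties that are defined by real or complex multiplication on the transcendental lattice.

\smallskip

The proofs take place at a single prime $p$, and they use neither heights nor point counting. Let $\varphi$ be a Frobenius automorphism of $\Qb_{p}$, and take $P\in Y(\Qb)\cap M^{[e+1]}$. The crystalline Frobenius identifies the de Rham realizations at $P,\varphi P,\ldots,\varphi^{f-1}P$. Under this identification all the Hodge lines become orthogonal to the same $e+1$ vectors. For $f$ as in \eqref{fdef} this is an overdetermined analytic condition on the tuple, and it no longer involves the special cycle through $P$. However, the condition is defined on an open tube, where an analytic set can have infinitely many components. Points on special cycles can be arbitrarily ramified, and they do accumulate at the boundary of this tube.

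The main step, Theorem \ref{tube}, excludes this for the points of $Y\cap M^{[e+1]}$. It shows that each of them is congruent to an unramified point modulo a fixed power $p^{\delta}$, whatever its Newton polygon and whatever the power of $p$ in the discriminant of $L(P)$. If $P$ is far from the unramified points, then moving a uniformizer modulo $p$ produces many points of $Y$ near $P$ to which all of $L(P)$ extends. The integral Hodge--Tate complex shows that at most one of the resulting $e+1$ equations is highly divisible by $p$. The other $e$ equations cannot have that many solutions on $Y$.

Several ingredients of this strategy have precedents. Frobenius lifts are used for the unramified points in the Manin--Mumford problem by Raynaud \cite{Ra} and Buium \cite{Bu}, and for the Zilber--Pink problem on curves in abelian varieties by Dogra and Pandit \cite{DP}. Coleman \cite{Co} bounds the ramification of torsion points on curves. The use of nowhere dense $p$-adic jumping loci comes from \cite{MaP}, and the transfer of the Ax--Schanuel theorem to $p$-adic period maps from Lawrence and Venkatesh \cite{LV}. Special endomorphisms are compared with their Frobenius conjugates in \cite{OA}, as part of a global height argument.

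\smallskip

Section \ref{Setup} collects the facts that we need about special endomorphisms and period maps. Section \ref{Ram} proves the bound on ramification. Section \ref{Frob} constructs the analytic set containing the Frobenius conjugates and deduces Theorem \ref{indiv}. Section \ref{CI} treats complete intersections and proves Theorem \ref{main}.

\section{Special Endomorphisms and Period Maps \label{Setup}}

The material of the first subsection is taken from Sections 3--5 of \cite{MP} and Section 4 of \cite{AGHM}. The second subsection introduces the transversality condition that is used throughout the paper. We fix $1\leq e\leq n-2$, and we view $\Qb$ as a subfield of $\C$.

\subsection{The Kuga--Satake Scheme}

Put $V=L\otimes\Q$, and let $C(L)$ be the Clifford algebra. The level of $M$ is a compact open subgroup of $\operatorname{GSpin}(V)(\mathbb{A}_{f})\cap C(L\otimes\widehat{\Z})^{\times}$, and we assume that the resulting arithmetic groups are torsion-free. The components of $M(\C)$ are quotients of a Hermitian domain $\cD$, which is open in the quadric $\cQ\subseteq\mathbb{P}(V_{\C})$ of isotropic lines.

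There is an even integer $N$ such that $M$ and its Kuga--Satake abelian scheme $A$ extend to a smooth quasi-projective scheme $\cM$ over $\Z[1/N]$ and an abelian scheme over it. We shall enlarge $N$ when needed, and $p$ always denotes a prime not dividing $N$. The first de Rham homology $\cH$ of $A$ sits in the exact sequence
\[0\to\omega_{A^{\vee}}\to\cH\to\Lie A\to0.\]
Left multiplication by $L$ on $C(L)$ gives a horizontal local direct summand $\cV\subseteq\End(\cH)$ of rank $n+2$. It carries the perfect quadratic form $x\mapsto x\circ x$, whose bilinear form we denote by $(\cdot,\cdot)$. The Hodge filtration consists of an isotropic line bundle $F^{1}\cV$ and of $F^{0}\cV=(F^{1}\cV)^{\perp}$. The sections of $F^{0}\cV$ preserve $\omega_{A^{\vee}}$, and those of $F^{1}\cV$ act as zero on both $\omega_{A^{\vee}}$ and $\Lie A$. We write $\gr^{0}\cV=F^{0}\cV/F^{1}\cV$. In a local horizontal frame the line $F^{1}\cV$ defines the period map, which is a local isomorphism from $M(\C)$ to $\cQ$. After $p$-adic completion and inverting $p$, the bundle $\cV$ is stable under conjugation by the crystalline Frobenius of $\cH$.

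For a geometric point $P$ of $M$ we set
\[L(P)=\big\{x\in\End(A_{P})\big|\;\text{the de Rham realization of $x$ lies in $\cV_{P}$}\big\}.\]
This is a positive definite lattice contained in $F^{0}\cV_{P}$, and its formation commutes with field automorphisms. Over $\C$ it consists of the integral Hodge classes in the Betti realization of $\cV$. Hence there is an isomorphism
\begin{equation} \label{Tate}
T_{p}A_{P}\cong C(L\otimes\Z_{p})
\end{equation}
under which $L(P)\otimes\Z_{p}$ becomes a \emph{direct summand} of $L\otimes\Z_{p}$, acting by left multiplication.

The set $M^{[k]}$ is a countable union of closed subvarieties defined over $\Qb$. It therefore suffices to consider algebraic points in Theorems \ref{main} and \ref{indiv}.

We normalize the valuation $v$ on $\C_{p}$ by $v(p)=1$, and for rational $\gamma$ we write $p^{\gamma}$ for an element of $\Qb_{p}$ of valuation $\gamma$. If $0<\delta\leq1$ then $\Zb_{p}/p^{\delta}$ is canonically an $\Fb_{p}$-algebra. A point $P\in\cM(\Zb_{p})$ can thus be compared modulo $p^{\delta}$ with its reduction $\overline{P}\in\cM(\Fb_{p})$.

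We shall use \emph{rigidity} in the following form: two endomorphisms of an abelian scheme over a local Artinian ring are equal if they agree over the residue field. A \emph{chart} is an affine open subscheme $U\subseteq\cM$ with \'etale coordinates $t=(t_{1},\ldots,t_{n})$, a generator $z$ of $F^{1}\cV$, and a basis of $\gr^{0}\cV$. We fix a finite covering of $\cM$ by charts.

\subsection{Leaves and Nondegenerate Subvarieties}

Take $y\in M(\C)$, and let $w=(w_{1},\ldots,w_{e})$ be vectors of $F^{0}\cV_{y}$ that are independent in $\gr^{0}\cV_{y}$. The \emph{leaf} $\cL(y,w)$ is the germ at $y$ of the locus on which the horizontal extensions of the $w_{i}$ are orthogonal to $F^{1}\cV$. Since the tangent space at $y$ is $\operatorname{Hom}(F^{1}\cV_{y},\gr^{0}\cV_{y})$, the leaf is smooth of codimension $e$. No rationality is required of $w$.

\begin{defn} \label{nondeg}
A closed subscheme $Y\subseteq M_{\C}$ is \emph{nondegenerate} if every $y\in Y(\C)$ is an isolated point of $Y\cap\cL(y,w)$ for every such $w$. A \emph{nondegenerate family} is a closed subscheme $\cY\subseteq\cM\times\cB$, with $\cB$ of finite type over $\Z[1/N]$, all of whose complex fibers are nondegenerate.
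\end{defn}

This condition depends only on the underlying set of $Y$, and it is preserved by finite unions. To verify it we use the Ax--Schanuel theorem of Mok, Pila, and Tsimerman. The following statement is Theorem 1.1 of \cite{MPT}, applied to the subvariety $S$.

\begin{thm} \label{AS}
Let $X=\Gamma\backslash\Omega$ be a connected Shimura variety, and let $\mathcal{G}$ be an irreducible analytic germ in $\Omega$. Let $\Lambda$ be its Zariski closure in the compact dual of $\Omega$, let $Z$ be the Zariski closure of its image in $X$, and let $S$ be the smallest weakly special subvariety containing $Z$. Then
\[\dim\Lambda+\dim Z\geq\dim\mathcal{G}+\dim S.\]
\end{thm}

\begin{cor} \label{typical}
A closed subvariety $Y$ of dimension $e$ with no atypical subvarieties of positive dimension is nondegenerate.
\end{cor}

\begin{proof}
Otherwise some $Y\cap\cL(y,w)$ contains the germ of a curve, which we lift to $\cD$. The leaf is open in an algebraic subvariety of $\cQ$ of dimension $n-e$, so $\dim\Lambda\leq n-e$. Theorem \ref{AS} then gives a subvariety $Z\subseteq Y\cap S$ of positive dimension with $\dim Z\geq e+\dim S-n+1$, contrary to the assumption.
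\end{proof}

\section{Ramification of Points on Special Cycles \label{Ram}}

The aim of this section is the following result.

\begin{thm} \label{tube}
Let $\cY\subseteq\cM\times\cB$ be a nondegenerate family. There exist $p_{0}$ and a rational number $0<\delta<1$ with the following property. Let $p\geq p_{0}$, $b\in\cB(\Fb_{p})$, and $P\in\cM(\Zb_{p})$. If $P\bmod p$ lies in $\cY_{b}(\Zb_{p}/p)$ and $\rk L(P)>e$, then
\[P\equiv\overline{P}\pmod{p^{\delta}}.\]
\end{thm}

Here $L(P)$ is the lattice attached to the generic fiber of $P$. In the proof we may assume that $\cB$ is affine and work in a single chart $U$.

\subsection{Truncated Equations for the Leaves}

Let $T$ be the affine scheme of tuples $(b,y,w_{1},\ldots,w_{e})$ with $b\in\cB$, $y\in U$, and $w_{i}\in F^{0}\cV_{y}$. By a \emph{minor} we mean one of the $e\times e$ minors $h\in\cO(T)$ of the images of the $w_{i}$ in $\gr^{0}\cV_{y}$. Let $T^{\circ}\subseteq T$ be the open set on which some minor is invertible.

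Take $m\geq1$, and invert $m!$. Over the ring $\cO(T)[s]/(s)^{m}$, with $s=(s_{1},\ldots,s_{n})$, there is a unique point $y+s$ of $U$ that lifts $y$ and has the coordinates $t(y)+s$. The Taylor series of the Gauss--Manin connection gives the parallel transport $\tau:\cV_{y}\to\cV_{y+s}$ over this ring. We define $\cA_{m}$ to be the quotient of $\cO(T)[s]/(s)^{m}$ by the equations of $\cY$ evaluated at $(y+s,b)$ and by the elements
\begin{equation} \label{leafeq}
\big(\tau w_{i},z(y+s)\big),\qquad1\leq i\leq e.
\end{equation}
It is a finite $\cO(T)$-algebra. At a complex point of $T^{\circ}$ its fiber is $\cO/\mathfrak{m}^{m}$, where $(\cO,\mathfrak{m})$ is the local ring of $\cY_{b}\cap\cL(y,w)$ at $y$. This ring is zero when $y\notin\cY_{b}$.

If $\dim_{\C}\cO/\mathfrak{m}^{m}<m$, then $\mathfrak{m}^{m-1}=0$ by Nakayama's lemma. Hence $y$ is a non-isolated point of the intersection if and only if the fiber of $\cA_{m}$ has dimension at least $m$ for every $m$. This is a Zariski closed condition on $T^{\circ}$. In particular, nondegeneracy is invariant under $\operatorname{Aut}(\C)$.

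\begin{lem} \label{wedge}
Let $\cY$ be a nondegenerate family. There are integers $D\geq2$ and $a\geq1$ such that, after inverting finitely many primes, $h^{a}$ annihilates $\bigwedge^{D}_{\cO(T)}\cA_{D^{2}}$ for every minor $h$.
\end{lem}

\begin{proof}
Consider the closed subsets of $T^{\circ}_{\Q}$ on which the fiber of $\cA_{m}$ has dimension at least $m$. They decrease with $m$, and by assumption their intersection is empty. So the set with index $D$ is empty for some $D\geq2$. The fibers of every $\cA_{m}$ over $T^{\circ}_{\Q}$ then have dimension less than $D$. The finite $\cO(T)$-module $\bigwedge^{D}\cA_{D^{2}}$ thus vanishes after tensoring with $\Q$ and inverting any minor, which is the assertion.
\end{proof}

\subsection{Divisibility of Special Endomorphisms}

Lemma \ref{wedge} is useful only at points where some minor has small valuation. A primitive special endomorphism can have a de Rham realization that is divisible by an arbitrarily large power of $p$, as happens for quasi-canonical liftings. We now show that this occurs in at most one direction.

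Write $\cO_{p}$ for the ring of integers of $\C_{p}$, and put $\varepsilon=\frac{1}{p-1}$. We need Th\'eor\`eme II.1.1 of Fargues \cite{Fa}. For odd $p$ and an abelian scheme $A$ over $\cO_{p}$, it states that the functorial Hodge--Tate maps form a complex
\begin{equation} \label{HT}
0\to\Lie A(1)\stackrel{\alpha}{\to}T_{p}A\otimes\cO_{p}\stackrel{\beta}{\to}\omega_{A^{\vee}}\to0
\end{equation}
whose cohomology is annihilated by $p^{\varepsilon}$.

\begin{lem} \label{minor}
Let $P\in U(\Zb_{p})$ satisfy $\rk L(P)>e$. Then there are $x_{1},\ldots,x_{e}\in L(P)$ whose images in $\gr^{0}\cV_{P}$ have a minor of valuation at most $e\varepsilon$.
\end{lem}

\begin{proof}
The elements of $L(P)$ extend to the abelian scheme $A_{P}$ over $\Zb_{p}$. Consider the elementary divisors of the map
\begin{equation} \label{togr}
L(P)\otimes\cO_{p}\to\gr^{0}\cV_{P}\otimes\cO_{p}.
\end{equation}
We claim that at most one of them has valuation larger than $\varepsilon$. Suppose otherwise. Then there are $\gamma>\varepsilon$ and elements $x$ and $x'$ of a basis of $L(P)\otimes\cO_{p}$ whose images are divisible by $p^{\gamma}$. As $F^{1}\cV$ acts as zero on $\Lie A$ and on $\omega_{A^{\vee}}$, both $x$ and $x'$ act on these two modules by multiples of $p^{\gamma}$.

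Put $H=T_{p}A_{P}\otimes\cO_{p}$ and take $\eta\in H$. Then $\beta(x\eta)=x\beta(\eta)$ lies in $p^{\gamma}\omega_{A^{\vee}}\subseteq p^{\gamma-\varepsilon}\beta(H)$. Hence $x\eta=p^{\gamma-\varepsilon}\eta_{1}+\eta_{2}$ with $\eta_{1}\in H$ and $\beta(\eta_{2})=0$. By \eqref{HT} we can write $p^{\varepsilon}\eta_{2}=\alpha(l)$, so that $p^{\varepsilon}x'\eta_{2}=\alpha(x'l)\in p^{\gamma}H$. It follows that
\[x'xH\subseteq p^{\gamma-\varepsilon}H.\]
We apply this to the unit element in \eqref{Tate}. The product $x'x$ then vanishes in the Clifford algebra $C(L\otimes\Fb_{p})$. But $x$ and $x'$ are linearly independent in $L\otimes\Fb_{p}$, because $L(P)\otimes\Z_{p}$ is a direct summand. So $x'x$ has the non-zero leading term $x'\wedge x$, and the claim follows.

The $e$ smallest elementary divisors of \eqref{togr} therefore have valuation at most $\varepsilon$. Their product generates the ideal of the $e\times e$ minors of \eqref{togr}, and this ideal can be computed in a $\Z$-basis of $L(P)$.
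\end{proof}

\subsection{Moving the Uniformizer}

\begin{proof}[Proof of Theorem \ref{tube}]
Take $D$ and $a$ from Lemma \ref{wedge}, and put $\delta=1/D^{2}$. Choose $p_{0}$ larger than $D^{2}$, than $2ae+1$, and than the primes that are inverted in that lemma. Suppose that $P\in U(\Zb_{p})$ satisfies the hypotheses but not the conclusion.

Let $E$ be a finite extension of $\Q_{p}$, with uniformizer $\pi$ and residue field $k$, such that $P$ and the elements of $L(P)$ are defined over $\cO_{E}$ and $b$ is defined over $k$. Then $\cO_{E}/p=k[u]/(u^{r})$, where $u$ is the image of $\pi$ and $r=1/v(\pi)$. We write
\[t_{j}(P)\equiv t_{j}(\overline{P})+g_{j}(\pi)\pmod{p},\qquad g_{j}\in uW(k)[u].\]
Since the coordinates are \'etale, our supposition means that $v\big(g_{j}(\pi)\big)<\delta$ for some $j$.

\smallskip

We first construct $D$ points of $\cY_{b}$ near $P$. Expand
\[g_{j}(\pi+X)-g_{j}(\pi)=\sum_{i\geq1}c_{j,i}X^{i},\qquad\text{and set}\qquad\mu(\gamma)=\min_{j,i}\big(v(c_{j,i})+i\gamma\big).\]
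The function $\mu$ is continuous, piecewise linear, increasing, and unbounded. Substituting $X=-\pi$ shows that $\mu\big(v(\pi)\big)<\delta$. Hence there is a rational $\gamma>v(\pi)$ with $\mu(\gamma)=\delta$. The polynomials
\[p^{-\delta}\big(g_{j}(\pi+p^{\gamma}X)-g_{j}(\pi)\big)\]
then lie in $\Zb_{p}[X]$, and one of them, say the one with $j=1$, has a non-constant reduction. Choose $\xi_{1},\ldots,\xi_{D}\in\Zb_{p}$ at which this reduction takes distinct values.

Let $R=\cO_{E'}/p$, where $E'$ is a finite extension of $E$ containing all of these elements. For $1\leq l\leq D$ the element $\pi+p^{\gamma}\xi_{l}$ has the same valuation as $\pi$. So there is a homomorphism of $k$-algebras
\[\rho_{l}:\cO_{E}/p\to R,\qquad u\mapsto\pi+p^{\gamma}\xi_{l}.\]
Let $P_{l}$ be the image of $P\bmod p$ under $\rho_{l}$. It lies in $\cY_{b}(R)$, because $\cY_{b}$ is a $k$-scheme. Put $s^{(l)}=t(P_{l})-t(P)$. By construction, $P_{l}\equiv P$ modulo the ideal $J=p^{\delta}R$, and
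\begin{equation} \label{dist}
v\big(s^{(l)}_{1}-s^{(l')}_{1}\big)=\delta\qquad\text{for }l\neq l'.
\end{equation}

\smallskip

Next we show that these points satisfy the equations \eqref{leafeq}. An element $x\in L(P)$ is an endomorphism of $A_{P}$ over $\cO_{E}/p$. Its base change along $\rho_{l}$ is an endomorphism $x^{(l)}$ of $A_{P_{l}}$, whose realization lies in $F^{0}\cV_{P_{l}}$. Over $R/J$ the abelian schemes $A_{P}$ and $A_{P_{l}}$ coincide. There $x$ and $x^{(l)}$ are equal by rigidity, since they agree over the residue field.

We have $J^{D^{2}}=0$ and $p>D^{2}$. Hence $J$ carries the nilpotent divided power structure whose operations of order at least $p$ vanish. By the functoriality of the Dieudonn\'e crystal (see Section 2.5 of \cite{BBM}), the resulting isomorphism $\cH_{P}\cong\cH_{P_{l}}$ over $R$ intertwines $x$ and $x^{(l)}$. This isomorphism is given by the Taylor series of the Gauss--Manin connection at $s^{(l)}$, in which the terms of order at least $D^{2}$ vanish. Thus $\tau x=x^{(l)}$ is orthogonal to $z(P_{l})$.

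\smallskip

Now take $x_{1},\ldots,x_{e}$ and the minor $h$ from Lemma \ref{minor}, and consider the $R$-valued point $(b,P,x_{1},\ldots,x_{e})$ of $T$. We have shown that $s\mapsto s^{(l)}$ defines an $R$-algebra homomorphism $\cA_{D^{2}}\otimes R\to R$ for each $l$. The determinant of these $D$ linear forms is a linear form on $\bigwedge^{D}(\cA_{D^{2}}\otimes R)$. Evaluating it on $1\wedge s_{1}\wedge\cdots\wedge s_{1}^{D-1}$ and using Lemma \ref{wedge}, we obtain
\[h^{a}\prod_{l<l'}\big(s^{(l')}_{1}-s^{(l)}_{1}\big)=0\qquad\text{in }R.\]
On the other hand, by \eqref{dist} and Lemma \ref{minor} this product has valuation at most
\[\frac{ae}{p-1}+\frac{D(D-1)}{2D^{2}}<1,\]
so it is not zero in $R$. This contradiction establishes the theorem.
\end{proof}

\begin{rmk}
The maps $\rho_{l}$ need not lift to characteristic zero, and the points $P_{l}$ need not be reductions of Galois conjugates of $P$. Note also that no smoothness of $\cY_{b}$ was used. We rely on this in the proof of part $(i)$ of Theorem \ref{main}.
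\end{rmk}

\section{Frobenius Conjugates \label{Frob}}

In this section we place the Frobenius conjugates of the points from Theorem \ref{tube} on an affinoid of small dimension.

\subsection{The Analytic Set}

Let $\Lambda\subseteq\cQ^{f}$ be the Zariski closure of the union of the sets $\big(\cQ\cap\mathbb{P}(W^{\perp})\big)^{f}$, where $W$ runs over the subspaces of $V_{\C}$ of dimension $e+1$ on which the bilinear form is non-singular. These subspaces form a variety of dimension $(e+1)(n+1-e)=f-1$, and each $\cQ\cap\mathbb{P}(W^{\perp})$ has dimension $c-1$. Hence
\begin{equation} \label{dimLambda}
\dim\Lambda\leq f-1+f(c-1)=fc-1.
\end{equation}
The variety $\Lambda$ is defined over $\Q$ and is invariant under $\operatorname{O}(V)$. It therefore defines a closed condition on $f$ isotropic lines in any quadratic bundle of rank $n+2$ in characteristic zero. We say that lines satisfying it are \emph{of type $\Lambda$}.

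Fix $p$, a rational number $0<\delta<1$, and an element $\varphi\in\operatorname{Gal}(\Qb_{p}/\Q_{p})$ inducing the $p$th power map $\Fr$ on $\Fb_{p}$. For a chart $U$, let $\mathsf{U}$ be the generic fiber of its $p$-adic completion. This is an affinoid over $\Q_{p}$ with $\mathsf{U}(\Qb_{p})=U(\Zb_{p})$. Let $\psi$ be the lift of Frobenius to the completion that is determined by $t_{i}\mapsto t_{i}^{p}$. The conditions
\begin{equation} \label{Tdef}
y_{j}\equiv\psi^{j}(y_{0})\pmod{p^{\delta}},\qquad0\leq j<f,
\end{equation}
define an affinoid subdomain $\mathsf{T}\subseteq\mathsf{U}^{f}$.

\begin{prop} \label{Sigma}
There is a closed analytic subset $\Sigma\subseteq\mathsf{T}$ with the following properties.
\begin{enumerate}[$(i)$]
\item In the formal neighborhood of a point of $\mathsf{T}(\C_{p})$, the set $\Sigma$ is the inverse image of $\Lambda$ under the period maps of the $f$ factors, taken in suitable horizontal frames. In particular $\dim\Sigma\leq fc-1$.
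\item If $P\in U(\Zb_{p})$ satisfies $\rk L(P)>e$ and $P\equiv\overline{P}\pmod{p^{\delta}}$, then the tuple $(P,\varphi P,\ldots,\varphi^{f-1}P)$ lies in $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
The bundle $\cH$ on $\mathsf{U}$ underlies a convergent $F$-isocrystal, which is functorial in the abelian scheme modulo $p^{\delta}$; see Section 2 of \cite{BO} and Section 3 of \cite{Og}. This has two consequences. First, the Taylor series of the connection converges on the pairs $(y,y')$ with $y\equiv y'\pmod{p^{\delta}}$. It gives a horizontal isomorphism $\cH_{y'}\cong\cH_{y}$ that commutes with the endomorphisms of $A_{y}\bmod p^{\delta}$. Second, the relative Frobenius of $A$ modulo $p$ gives a horizontal isomorphism $\cH_{\psi(y)}\cong\cH_{y}$. For an endomorphism $x$ of $A_{y}\bmod p^{\delta}$, it takes the Frobenius twist $x^{(p)}$ to $x$.

Conjugation by either isomorphism preserves $\cV$ and its quadratic form. Composing them, we obtain over $\mathsf{T}$ the horizontal isometries
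\[\Phi_{j}:\cV_{y_{j}}\to\cV_{\psi^{j}(y_{0})}\to\cV_{y_{0}},\qquad0\leq j<f.\]
We define $\Sigma$ by the condition that the lines $\Phi_{j}(F^{1}\cV_{y_{j}})$ are of type $\Lambda$. In formal horizontal frames each $\Phi_{j}$ is a constant orthogonal matrix, which we can absorb into the frame of the $j$th factor. The formal period maps are isomorphisms, so part $(i)$ follows from \eqref{dimLambda}.

Let $P$ be as in part $(ii)$. Both $\varphi^{j}P$ and $\psi^{j}(P)$ are congruent to $\Fr^{j}\overline{P}$ modulo $p^{\delta}$, so the tuple lies in $\mathsf{T}$. For $x\in L(P)$, the endomorphisms $\varphi^{j}x$ and $x^{(p^{j})}$ agree over $\Fb_{p}$. By rigidity they agree modulo $p^{\delta}$, and hence $\Phi_{j}(\varphi^{j}x)=x$. As $\varphi^{j}x$ lies in $L(\varphi^{j}P)$, it is orthogonal to $F^{1}\cV_{\varphi^{j}P}$. All the lines $\Phi_{j}(F^{1}\cV_{\varphi^{j}P})$ are thus orthogonal to $L(P)$. Since $L(P)$ is positive definite, any $e+1$ independent elements of it span a subspace of $\cV_{P}$ of dimension $e+1$ on which the form is non-singular. So these lines are of type $\Lambda$.
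\end{proof}

\subsection{Subvarieties with Independent Conjugates}

\begin{proof}[Proof of Theorem \ref{indiv}]
Put $Y_{j}=\sigma^{j}Y$, and let $K$ be a Galois number field over which $Y$ is defined. After enlarging $N$, the closure $\cY$ of $Y$ in $\cM\times\operatorname{Spec}\cO_{K}[1/N]$ is proper over $\cO_{K}[1/N]$. It is a nondegenerate family, by Corollary \ref{typical} and the invariance of nondegeneracy under $\operatorname{Aut}(\C)$. Let $p_{0}$ and $\delta$ be given by Theorem \ref{tube}. Chebotarev's theorem provides a prime $p\geq p_{0}$ that is unramified in $K$, and an embedding $\Qb\to\Qb_{p}$, such that $\varphi$ agrees with $\sigma$ on $K$.

Assume that the points $P\in Y(\Qb)\cap M^{[e+1]}$ are Zariski dense in $Y$. By properness they extend to $\Zb_{p}$, and Theorem \ref{tube} applies to all of them. Those lying in $U(\Zb_{p})$ are still dense for some chart $U$. Let $Z\subseteq\prod_{j}Y_{j}$ be a component of the Zariski closure of the corresponding tuples $(P,\varphi P,\ldots,\varphi^{f-1}P)$ that dominates $Y_{0}$. Applying $\varphi^{j}$ to the first coordinates shows that $Z$ dominates every $Y_{j}$. We also have $\dim Z\leq fe$.

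By Proposition \ref{Sigma}, the points of the affinoid $\Sigma\cap Z^{\mathrm{an}}$ over $\C_{p}$ are Zariski dense in $Z$. An affinoid has finitely many irreducible components, so one component $\Sigma'$ is already Zariski dense. Choose $\xi\in\Sigma'(\C_{p})$. The maps
\[\cO(Z_{\C_{p}}\cap U^{f})\to\cO(\Sigma')\to\widehat{\cO}_{\Sigma',\xi}\]
are injective. In other words, no non-zero regular function on $Z\cap U^{f}$ vanishes on the formal germ of $\Sigma\cap Z^{\mathrm{an}}$ at $\xi$.

We now choose an isomorphism of fields $\C_{p}\cong\C$ over $\Qb$. The formal period maps are defined algebraically by the connection and the filtration, so they become the Taylor expansions of the complex period maps at the image of $\xi$. By part $(i)$ of Proposition \ref{Sigma}, our formal germ becomes the completion of a complex analytic germ. The latter consists of the points of $Z$ whose periods lie in $g\Lambda$, for some fixed $g\in\operatorname{O}(V_{\C})^{f}$. One of its finitely many branches is therefore Zariski dense in $Z$. Let $S$ be the smallest weakly special subvariety of $M^{f}$ containing $Z$. Theorem \ref{AS} and \eqref{dimLambda} give
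\begin{equation} \label{dimS}
\dim S\leq\dim\Lambda+\dim Z\leq fc-1+fe<fn.
\end{equation}

It remains to contradict \eqref{dimS}. Write $\mathfrak{g}=\mathfrak{so}(V_{\mathbb{R}})$. The variety $S$ is the image of a totally geodesic orbit in $\cD^{f}$ of a group with a semisimple Lie algebra $\mathfrak{h}\subseteq\mathfrak{g}^{f}$. For $i\neq j$, the projection of $Z$ to $Y_{i}\times Y_{j}$ dominates both factors. By Hecke independence, the corresponding projection of $S$ is a full component of $M\times M$. The projection of $\mathfrak{h}$ to $\mathfrak{g}\oplus\mathfrak{g}$ then contains the non-compact part of a Cartan decomposition. This part generates $\mathfrak{g}\oplus\mathfrak{g}$, so the projection is onto.

Hence, given $i\neq j$, the algebra $\mathfrak{h}$ has elements with an arbitrary $i$th coordinate and a vanishing $j$th coordinate. Since $\mathfrak{g}$ is perfect, iterated brackets of such elements over all $j\neq i$ span the $i$th summand of $\mathfrak{g}^{f}$. Thus $\mathfrak{h}=\mathfrak{g}^{f}$ and $\dim S=fn$, which is the required contradiction.
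\end{proof}

\section{Complete Intersections \label{CI}}

For complete intersections, a dimension count in the universal family replaces the Ax--Schanuel theorem. Let $\cM^{\mathrm{BB}}$ be the closure of $M^{\mathrm{BB}}$ in projective space over $\Z[1/N]$. After enlarging $N$ it contains $\cM$ as an open subscheme. We use the notation $Y_{b}\subseteq\cM^{\mathrm{BB}}$ for tuples of forms with coefficients in any $\Z[1/N]$-algebra. We put $\nu=(e+1)(n+1)$, and note that $\nu\geq f$.

\subsection{Nondegeneracy}

\begin{lem} \label{generic}
If $d_{i}\geq\nu$ for all $i$, then for $b$ in a dense open subset of $B_{\Q}$ the scheme $Y_{b}$ is contained in $M$, smooth of pure dimension $e$, and nondegenerate.
\end{lem}

\begin{proof}
The boundary of $M^{\mathrm{BB}}$ has dimension at most 1, and $c\geq2$. So the first two properties follow from Bertini's theorem.

Consider the triples $(b,y,w)$ for which $y$ is a non-isolated point of $Y_{b}\cap\cL(y,w)$. We saw in Section \ref{Ram} that they form a Zariski closed set. The pairs $(y,w)$ form a variety of dimension $n+e(n+1)=\nu-1$. It therefore suffices to show that the fiber $\mathcal{C}\subseteq B_{\C}$ over each pair has codimension at least $\nu$.

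The fiber $\mathcal{C}$ is a closed cone. Choose linear forms $l_{0},\ldots,l_{c}$ with $l_{0}(y)\neq0$ such that the functions $l_{i}/l_{0}$ are local coordinates on $\cL(y,w)$ centered at $y$. For a polynomial $g$ in one variable of degree at most $\nu$, define $b$ by $b_{i}=l_{0}^{d_{i}}g(l_{i}/l_{0})$. If $g\neq0$, then near $y$ these forms have no common zero on the leaf other than possibly $y$. We have thus found a linear subspace of dimension $\nu+1$ that meets $\mathcal{C}$ only at the origin. Hence $\mathcal{C}$ has codimension at least $\nu+1$.
\end{proof}

\subsection{A Closed Set of Measure Zero}

\begin{lem} \label{measure}
Let $\mathsf{S}$ be an affinoid of dimension less than $m$ over a finite extension of $\Q_{p}$, and let $\theta:\mathsf{S}\to\mathbb{A}^{m}$ be an analytic map. Then $\Z_{p}^{m}\cap\theta\big(\mathsf{S}(\Qb_{p})\big)$ is closed in $\Z_{p}^{m}$ and has Haar measure zero.
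\end{lem}

\begin{proof}
If $x\in\Z_{p}^{m}$ is not in the image, then the functions $\theta_{i}-x_{i}$ generate the unit ideal of $\cO(\mathsf{S})$. The function $\max_{i}|\theta_{i}-x_{i}|$ is then bounded away from zero on $\mathsf{S}$, so a neighborhood of $x$ misses the image.

For the second assertion, it suffices to consider $\mathsf{S}(E)$ for one finite extension $E$, since there are countably many of them. In characteristic zero we can decompose $\mathsf{S}$ into finitely many smooth locally closed analytic subsets, on each of which $\theta$ has constant rank. This rank is less than $m$. By the constant rank theorem, $\theta\big(\mathsf{S}(E)\big)$ is covered by the zero sets of countably many non-zero convergent power series on balls in $E^{m}$. Each such zero set meets $\Z_{p}^{m}$ in a set of measure zero.
\end{proof}

\begin{prop} \label{class}
Assume that $d_{i}\geq\nu$ for all $i$. Let $\cY$ be a nondegenerate family, and let $p\geq p_{0}$ be as in Theorem \ref{tube}. Let $\mathfrak{p}$ be an unramified prime of $K$ above $p$, and let $\overline{b}\in B(\cO_{K}/\mathfrak{p})$ satisfy the following conditions:
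\begin{enumerate}[$(a)$]
\item The scheme $Y_{\overline{b}}$ is contained in $\cM$, and over $\Fb_{p}$ it is a fiber of $\cY$.
\item Every closed point of $Y_{\overline{b}}$ has degree at least $f$ over $\F_{p}$.
\end{enumerate}
Then the elements $b\in B(\cO_{K})$ that reduce to $\overline{b}$, and for which $Y_{b}$ meets $M^{[e+1]}$, have density zero.
\end{prop}

\begin{proof}
Fix an embedding $\Qb\to\Qb_{p}$ inducing $\mathfrak{p}$. Let $r$ be the residue degree of $\mathfrak{p}$, and put $m=r\dim B$. For a chart $U$, let $\mathsf{S}$ be the affinoid of the tuples
\[\Big((y_{j})_{0\leq j<f},\big(b^{(i)}\big)_{i\in\Z/r\Z}\Big)\quad\text{with}\quad(y_{j})_{j}\in\Sigma,\quad b^{(i)}\equiv\Fr^{i}\overline{b}\pmod{p},\quad y_{j}\in Y_{b^{(j)}}.\]

We first bound its dimension. At a point of $\mathsf{S}$ the reduction $\overline{y}_{0}$ lies on $Y_{\overline{b}}$, and $\overline{y}_{j}=\Fr^{j}\overline{y}_{0}$ by \eqref{Tdef}. Suppose that $y_{j}=y_{j'}$ with $j<j'$ and $j\equiv j'\pmod{r}$. Then $\overline{y}_{0}$ is a point of $Y_{\overline{b}}$ over the field with $p^{j'-j}$ elements, which is excluded by condition $(b)$. So the points at which a given $b^{(i)}$ is required to vanish are distinct. There are at most $f$ of them, and hence they impose independent conditions on forms of degree at least $f$. Every non-empty fiber of $\mathsf{S}\to\Sigma$ thus has dimension $m-fc$, and Proposition \ref{Sigma} gives
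\[\dim\mathsf{S}\leq(fc-1)+(m-fc)<m.\]

Let $\Omega\subseteq B(\cO_{K,\mathfrak{p}})$ be the residue class of $\overline{b}$, where $\cO_{K,\mathfrak{p}}$ is the completion. By the linear independence of automorphisms, the map $b\mapsto(\varphi^{i}b)_{i\in\Z/r\Z}$ identifies $\Omega$ with $\Z_{p}^{m}$ in suitable affine coordinates on $B^{r}$ over $K_{\mathfrak{p}}$. By Lemma \ref{measure}, the elements of $\Omega$ that lie in the image of $\mathsf{S}(\Qb_{p})$ form a closed set of measure zero. Let $\mathcal{E}$ be the union of these sets over the finitely many charts.

Now let $b\in B(\cO_{K})\cap\Omega$ and $P\in Y_{b}(\Qb)\cap M^{[e+1]}$. The point $P$ extends to a $\Zb_{p}$-valued point of $\cM^{\mathrm{BB}}$, which modulo $p$ lies on $Y_{\overline{b}}$. By condition $(a)$ it is a point of $\cM(\Zb_{p})$ to which Theorem \ref{tube} applies. Part $(ii)$ of Proposition \ref{Sigma} then shows that $\big((\varphi^{j}P)_{j},(\varphi^{i}b)_{i}\big)$ is a point of $\mathsf{S}$ for some chart. Hence $b\in\mathcal{E}$. Being compact of measure zero, $\mathcal{E}$ is covered by finitely many congruence classes of arbitrarily small total measure. So $B(\cO_{K})\cap\mathcal{E}$ has density zero.
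\end{proof}

\subsection{Choosing the Residue Class}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generic}, $Y_{b}$ is a smooth complete subvariety of $M$ of pure dimension $e$ for all $b$ outside a proper Zariski closed set. Such a set has density zero. It thus remains to find residue classes to which Proposition \ref{class} applies.

We begin with part $(ii)$, for which we only need $d_{i}\geq\nu$. Choose a non-zero polynomial $\Delta$ on $B$ with integral coefficients whose non-vanishing locus $\cB$ has its generic fiber in the open set of Lemma \ref{generic}. After enlarging $N$, the schemes $Y_{b}$ with $b\in\cB$ lie in $\cM$, and they form a nondegenerate family. Let $\mathfrak{p}$ be a prime of residue degree at least $f$ and of large characteristic. Then every $\overline{b}$ with $\Delta(\overline{b})\neq0$ satisfies condition $(a)$, and condition $(b)$ holds trivially. The upper density of the exceptional $b$ is therefore at most $\deg\Delta/|\cO_{K}/\mathfrak{p}|$. As $\mathfrak{p}$ can be arbitrarily large, this density is zero.

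\smallskip

For part $(i)$ we use a prime of degree one, and we enforce condition $(b)$ by making the first equation a product of norms. Fix two distinct primes $\ell$ and $\ell'$ that are larger than $f$ and $n$. Every large $d_{1}$ can be written as $\ell d+\ell'd'$ with $d,d'\geq\nu$. Let $B'$ be the affine space of the tuples of forms
\[\big((G_{i})_{i\in\Z/\ell\Z},(G'_{i})_{i\in\Z/\ell'\Z},b_{2},\ldots,b_{c}\big),\qquad\deg G_{i}=d,\quad\deg G'_{i}=d'.\]
We map $B'$ to $B$ by setting $b_{1}=\prod_{i}G_{i}\prod_{i}G'_{i}$. Then $Y_{b}$ is a union of $\ell+\ell'$ complete intersections, to each of which Lemma \ref{generic} applies. Hence, after enlarging $N$, there is a non-zero integral polynomial $\Delta'$ on $B'$ with two properties. First, over its non-vanishing locus the schemes $Y_{b}$ lie in $\cM$ and form a nondegenerate family. Second, over this locus the $G_{i}$ have no common zero on $\cM^{\mathrm{BB}}$, and neither do the $G'_{i}$. The latter can be arranged because $\ell$ and $\ell'$ exceed $n$.

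Let $p$ be a large prime that splits completely in $K$, and let $\mathfrak{p}$ divide $p$. Consider the points of $B'(\Fb_{p})$ with
\[G_{i+1}=\Fr G_{i},\qquad G'_{i+1}=\Fr G'_{i},\qquad\Fr b_{j}=b_{j}\quad(2\leq j\leq c),\]
where $\Fr$ acts on the coefficients. They form the $\F_{p}$-span of a basis of $B'(\Fb_{p})$. For large $p$ the reduction of $\Delta'$ is a non-zero polynomial of degree less than $p$, so it is non-zero at one of these points. The image $\overline{b}$ of this point lies in $B(\F_{p})$ and satisfies condition $(a)$.

To check condition $(b)$, suppose that $y\in Y_{\overline{b}}(\F_{p^{j}})$ with $j<f$. Then one factor of $b_{1}$ vanishes at $y$, say $G_{i}$. Applying $\Fr^{j}$ shows that $G_{i+j}(y)=0$. Since $j$ is prime to $\ell$, all the $G_{i}$ vanish at $y$, which is impossible. The same argument applies to the $G'_{i}$.

By Proposition \ref{class}, all $b\equiv\overline{b}\pmod{\mathfrak{p}}$ outside a set of density zero have the required properties. This congruence class has density $p^{-\dim B}>0$, and the proof is complete.
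\end{proof}

\begin{proof}[Proof of Corollary \ref{K3}]
Let $L$ be the primitive cohomology lattice of a K3 surface of degree $2d$, with the sign of the form reversed, so that $n=19$. By the Torelli theorem and the surjectivity of the period map, there is a finite morphism from $M$ onto the coarse moduli space, defined over $\Qb$. The surface attached to $P$ has Picard number $1+\rk L(P)$. We take the image of a component of one of the varieties $Y_{b}$ from Theorem \ref{main}.
\end{proof}

\end{document}
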